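\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\mathbf n}
\newcommand{\av}{\mathbf a}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fe}{\mathfrak e}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\title[The Gauss map of complete Willmore surfaces]{\bf 3-circle theorem and the Gauss map of complete Willmore surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Willmore surface in $\R^3$ whose Gauss image lies in a closed hemisphere is a plane or a cylinder over Euler's rectangular elastica. Nothing is assumed about energy, area, curvature, topology, properness or embeddedness. We also prove a local version: under the same condition on the Gauss map, the surface is close to such a cylinder wherever its curvature is large. The proof combines a conservation law with a 3-circle lemma along the nodal lines of the mean curvature.
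\end{abstract}
\maketitle

\section{Introduction}

The analysis of a conformally invariant variational problem usually begins with an energy bound. Small energy gives $\epsilon$-regularity and a gap theorem, and finite energy allows one to remove singularities and to describe bubbling. For minimal surfaces in $\R^3$ there is a second source of control, which needs no energy bound: a restriction on the Gauss map. Bernstein's theorem is the first instance. Osserman \cite{O} passed from entire graphs to arbitrary complete surfaces, and Heinz \cite{He} and Schoen \cite{S} proved local curvature estimates. Hoffman, Osserman and Schoen \cite{HOS} showed that a complete surface of constant mean curvature whose Gauss image lies in a closed hemisphere is a plane or a circular cylinder. All these results concern equations of second order.

A surface in $\R^3$ is Willmore if its mean curvature $H$ and the trace-free part $A^\circ$ of its second fundamental form $A$ satisfy the fourth order equation
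\begin{equation}\label{eqn:W}
\Delta H+|A^\circ|^2H=0 .
\end{equation}
Here the first kind of theory is well developed. The $\epsilon$-regularity, gap and removability theorems are due to Kuwert and Sch\"atzle \cite{KS1,KS2} and Rivi\`ere \cite{R}. Li and Yin \cite{LY1} derived gap and removability theorems, as well as the energy identity of \cite{BR}, from conservation laws and a 3-circle theorem (see also \cite{LYZ}).

The published results of the second kind concern entire graphs and need a further hypothesis. An entire Willmore graph is a plane if $A\in L^2$ (Chen and Lamm \cite{CL}), if $H\in L^2$ (Luo and Sun \cite{LS}), if it is radially symmetric (Chen and Li \cite{CLi}), or if $|x||A|$ is small near infinity (Li and Yin \cite{LY2}). This leaves two questions.

\medskip
{\it {\bf Q1:} Which complete Willmore surfaces have their Gauss image in a hemisphere?

{\bf Q2:} Can this condition replace small energy in the local regularity theory?}
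\medskip

There is one nonflat example. The \emph{rectangular elastica} is the plane curve, unique up to similarity, whose curvature is a nonconstant solution of $2\kappa''+\kappa^3=0$. If $T,N$ is its Frenet frame, the vector $J=\kappa^2T+2\kappa'N$ is constant. So the curve is an embedded periodic wave advancing in the direction $J$, and its normals at consecutive inflection points are $J/|J|$ and $-J/|J|$. We call the cylinder over this curve an \emph{elastica cylinder}. It is Willmore, and its Gauss image is a closed half of a great circle. Its \emph{width} is the distance between the tangent planes along two consecutive inflection lines.

Our main result is:

\begin{thm}\label{thm:main}
Let $f:\Sigma\to\R^3$ be a complete connected Willmore immersion whose Gauss image lies in a closed hemisphere. Then $\Sigma$ is a plane or an elastica cylinder.
\end{thm}

The width of an elastica cylinder can be arbitrarily small, so the hemisphere condition does not bound the curvature. The next theorem says that this is the only way in which a bound can fail.

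\begin{thm}\label{thm:local}
For every $k\in\mathbb N$ there is $C_k$ with the following property. Let $\Sigma$ be a Willmore surface whose Gauss image lies in a closed hemisphere. Suppose that the intrinsic ball $B_R(p)$ is relatively compact and that $|A(p)|\ge C_k/R$. Then, after a dilation, a neighborhood of $p$ is a normal graph of $C^k$ norm less than $1/k$ over a ball of radius $k$ in an elastica cylinder of width $1$, with $p$ lying over the center.
\end{thm}

\begin{cor}\label{cor}
Let $\Sigma$ be a connected Willmore surface with unit normal $\n$, and put $\nu=\n\cdot e_3$. Assume that $\nu\ge0$.
\begin{enumerate}
\item If $\nu\ge\delta>0$ on the set $\{H=0\}$, then $|A(p)|\le C(\delta)/R$ whenever $B_R(p)$ is relatively compact.
\item If $\Sigma$ is complete and $\nu>0$ everywhere, then $\Sigma$ is a plane.
\end{enumerate}
\end{cor}

\begin{rem}
Part (2) contains the four results on graphs quoted above. In Theorem \ref{thm:main}, however, the surface is not assumed to project injectively or properly to a plane, and it may have vertical tangent planes. The codimension is essential, since the graph of any entire holomorphic function is a Willmore surface in $\R^4$.
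\end{rem}

The proof starts from the conservation law for vertical translations, whose flux is the residue $\tau_1$ of \cite{LY1} (see also \cite{B,DD,KS2,R}). We apply it separately on each nodal domain of $H$. The boundary terms then have a sign, and they define a positive measure $\mu$ on $\{H=0\}$ (Section \ref{sec:law}). The aim is to prove that $\mu=0$.

In Section \ref{sec:proj} we show that, under a condition which our blow-up limits will satisfy, the horizontal projection has multiplicity one. The continuation of a surface along a vertical asymptote used there is adapted from Hauswirth, Rosenberg and Spruck \cite{HRS}. In Section \ref{sec:zero} we classify the surfaces with bounded curvature and $\mu=0$. Their nodal lines are umbilic curves, across which the conformal Gauss map can be reflected; for such curves see \cite{BB,MM}.

The main difficulty is that the surface may contain large regions which look like elastica cylinders of very small width. They have enormous energy and almost no $\mu$-mass, so they defeat a cut-off argument. In Section \ref{sec:3c} we prove, by the compactness method of \cite{LY1,QT}, a 3-circle lemma for the failure of the reflection symmetry in such a region. It yields a Riccati inequality along each nodal line. We use this twice: in Section \ref{sec:small} to control the smallest scales, and in Section \ref{sec:proof} to remove these regions from the cut-off argument.

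\section{A conservation law on nodal domains}\label{sec:law}

Throughout, $f:\Sigma\to\R^3$ is a Willmore immersion of a connected surface with $\nu=\n\cdot e_3\ge0$. It is real analytic. Our conventions are $d\n=-A$ and $\Delta f=2H\n$, so that $|A^\circ|^2=2H^2-2K$. The horizontal projection $\pr:\Sigma\to\R^2$ has Jacobian $\nu$. Balls $B_r(p)$ are intrinsic. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. If $\nu\equiv0$ on an open set, then $\Sigma$ is part of a vertical cylinder, hence of a plane or an elastica cylinder.

\subsection{The conformal Gauss map}
Write $\R^{4,1}=\R^3\oplus\R o\oplus\R\infty$, where $o,\infty$ are null and $\langle o,\infty\rangle=-1$. Put
\[
\tilde f=f+o+\tfrac12|f|^2\infty,\qquad Y=H\tilde f+\n+(f\cdot\n)\infty .
\]
We use the following facts from Bryant \cite{Br}. The map $Y$ is conformal, and
\begin{equation}\label{eqn:Y}
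\langle Y,Y\rangle=1,\quad dY=\tilde f\,dH-d\tilde f\circ A^\circ,\quad \Delta Y+|\nabla Y|^2Y=0,\quad |\nabla Y|^2=|A^\circ|^2 .
\end{equation}
The differential $Q=\langle Y_{\zeta\zeta},Y_{\zeta\zeta}\rangle d\zeta^4$ is holomorphic. Away from umbilic points, exactly two null lines are orthogonal to $Y$ and $dY$. One is spanned by $\tilde f$. If $\Sigma$ is not totally umbilic, the other extends to an analytic map $\hat f:\Sigma\to\R^3\cup\{\infty\}$, the dual surface (see also \cite{DW}).

If $H(p)=0$, the Lorentz reflection in $Y(p)$ fixes $\infty$ and induces the Euclidean reflection in the tangent plane at $p$. We denote both reflections by the same letter.

\subsection{The nodal flux}
For $\av\in\R^3$, both $H=-\langle Y,\infty\rangle$ and $b_\av=\langle Y,\av\rangle=\n\cdot\av+Hf\cdot\av$ are annihilated by $\Delta+|A^\circ|^2$. Hence
\[
V_\av=H\nabla b_\av-b_\av\nabla H=-HA^\circ(\av^\top)-(\n\cdot\av)\nabla H
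\]
is divergence free. Let $Z=\{H=0\}$ and $\sigma=\operatorname{sign}H$. If $H\not\equiv0$, then $\nabla H\ne0$ on $Z$ outside a discrete set. The divergence theorem on each nodal domain gives, for compactly supported Lipschitz $\xi$,
\begin{equation}\label{eqn:flux}
\int_\Sigma\sigma V_\av\cdot\nabla\xi=2\int_Z\xi\,(\n\cdot\av)|\nabla H|\,d\mathcal H^1 .
\end{equation}
The \emph{nodal flux} is the measure $\mu=\nu|\nabla H|\,\mathcal H^1|_Z\ge0$; we put $\mu=0$ if $H\equiv0$. We write $V=V_{e_3}$, and define $L$ locally, up to a constant, by $V\cdot\nabla\xi\,dA=d\xi\wedge dL$.

\subsection{Curvature scale and regular points}
Let $\lambda(p)$ be the supremum of those $r$ for which $B_r(p)$ is relatively compact and $|A|\le1/r$ on $B_r(p)$. This function is positive and $1$-Lipschitz, and it is finite unless $\Sigma$ is a plane. By elliptic regularity $|\nabla^mA|\le C_m\lambda(p)^{-m-1}$ on $B_{3\lambda(p)/4}(p)$. So pointed surfaces subconverge smoothly wherever $\lambda$ stays locally bounded below. We write $\dist_*$ for the distance of the metric $\lambda^{-2}g$. A $\dist_*$-ball of radius $R$ is covered by $C(R)$ balls of the form $B_{\lambda(q)/100}(q)$.

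We shall often use \emph{point selection}. Let $\varphi>0$ be a function on a set $S\subset\Sigma$, locally bounded away from zero. Let $p\in S$, with $B_{2j\varphi(p)}(p)$ relatively compact. Then there is $q\in S$ such that $\varphi(q)\le\varphi(p)$, $B_{j\varphi(q)}(q)\subset B_{2j\varphi(p)}(p)$, and $\varphi\ge\varphi(q)/2$ on $S\cap B_{j\varphi(q)}(q)$.

Fix a large $R_0$ and then a small $\epsilon_0$. A point $p$ is \emph{regular} if, after a dilation, a neighborhood of $p$ is a normal graph of $C^6$ norm at most $\epsilon_0$ over a ball of radius $R_0$ in an elastica cylinder of width $1$, with $p$ over the center. It is \emph{shallow} if, in addition, the cylinder can be chosen with rulings making an angle at most $\pi/4$ with the horizontal plane.

On an elastica cylinder $Q$ is constant in flat coordinates. Along an inflection line with unit tangent $T$, \eqref{eqn:Y} gives $Q(T,T,T,T)=-|\nabla H|^2/4\neq0$. So we can choose $R_0,\epsilon_0$ such that the following holds near each regular point $p$.
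\begin{itemize}
\item There is a conformal coordinate $\zeta=s+it$, covering a large square, with $Q=-d\zeta^4$. On the square, $\lambda\approx\lambda(p)$ and $|d\zeta|\approx1/\lambda$.
\item In the square, $Z$ consists of at least five graphs $t=t_j(s)$ with $|t_j'|\le1/2$ and $t_{j+1}-t_j\approx1$. On them $|\nabla H|\approx\lambda^{-2}$. The normals of consecutive graphs are nearly opposite, so that $\nu\le1/2$ on $Z$.
\end{itemize}
The arcs $s=\mathrm{const}$ do not depend on the chart. We call them \emph{transversals}. A transversal joining two consecutive nodal lines is a \emph{cross segment}. If its endpoints are $y,y'$, we attach to it the numbers
\[
F=L(y')-L(y),\qquad \tfrac12\big|(\n(y)-\n(y'))\cdot(f(y')-f(y))\big| .
\]
We let $d$ be the average in $s$ of the second number against a fixed bump function supported in $(-1,1)$. Then $d\approx\lambda$ and $|F|\lesssim1/\lambda$. On an elastica cylinder with rulings $T$ we have $V\cdot T=H^2\,T\cdot e_3$. Hence
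\begin{equation}\label{eqn:F}
|F|\gtrsim1/\lambda\quad\text{near a regular point which is not shallow.}
\end{equation}

Finally, $\nu\ge0$ and $|\nabla^2\nu|\lesssim\lambda^{-2}$ imply $\lambda|\nabla\nu|\lesssim\sqrt\nu$. Since $\nabla\nu=-A(e_3^\top)$ and $A$ is trace-free on $Z$, we obtain
\begin{equation}\label{eqn:glaeser}
\lambda|A|\lesssim\sqrt\nu\quad\text{on $Z$ near a regular point.}
\end{equation}

\section{The horizontal projection}\label{sec:proj}

\begin{pro}\label{pro:proj}
Let $\Sigma$ be complete, and suppose that for some $c_0>0$ every point with $\lambda<c_0$ is shallow. Then
\begin{equation}\label{eqn:P}
\int_{\pr^{-1}(U)}\nu\,dA\le|U|\qquad\text{for every Borel set }U\subset\R^2 .
\end{equation}
If $\nu\not\equiv0$, then $\Sigma$ is simply connected.
\end{pro}

\begin{proof}
Assume $\nu\not\equiv0$. Say that $p$ has property $(A_r)$ if $\pr$ maps a neighborhood of $p$ homeomorphically onto the disk of radius $r$ about $\pr(p)$.

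Near a point with $\nu=0$, the surface is a graph $x=v(y,z)$ with $v_z\ge0$, in suitable horizontal coordinates. So $\pr$ is a local homeomorphism there, unless $\Sigma$ contains a vertical segment and hence a vertical line. This cannot happen near a shallow point $q$. By a degree argument, $q$ has $(A_{c\lambda(q)})$, with a neighborhood of diameter $\lesssim\lambda(q)$. If $\lambda(p)$ is much smaller than $c_0$, then $B_{c_0/2}(p)$ consists of shallow points, and a disk of definite size can be lifted. Thus there are $c_1,r_0>0$ such that $(A_{r_0})$ holds at every point with $\lambda<c_1$ or $\nu\ge1/100$.

Suppose that $p$ does not have $(A_{r_0/2})$. Choose horizontal coordinates centered at $\pr(p)$, with the $x$-axis along the horizontal part of $-\n(p)$. Fix $\delta\ll c_1$, and then $\delta'\ll\min(\delta,r_0)$. We continue the graph $x=v(y,z)$, $|y|<\delta$, upwards and downwards as long as $|v(0,z)|<\delta'$.

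A point $(v(0,z),0,z)$ reached in this way does not have $(A_{r_0})$, for otherwise $p$ would have $(A_{r_0/2})$. So it has $\lambda\ge c_1$ and $\nu<1/100$. The function $v(\cdot,z)-v(\cdot,z(p))$ has one sign and bounded second derivative, and it is smaller than $\delta'$ in modulus at $0$. Hence $v_y(0,z)$ remains small, and nothing obstructs the continuation. We obtain a \emph{band} over an interval of heights. At a finite end of the interval, $|v(0,\cdot)|=\delta'$. At an infinite end, $v(\cdot,z)$ converges monotonically, and vertical translates of the band converge to a piece of a vertical cylinder. So the limit is an arc of a line, or of a rectangular elastica with bounded curvature.

Add these limit arcs to $\Sigma$ as a boundary. Each boundary point lies in the middle of the limit arc of some band, because the points high (or low) on a band near it fail $(A_{r_0/2})$. By analytic continuation, each boundary component therefore projects homeomorphically onto a complete line or elastica $\Gamma$. Along this component, glue in the side of $\Gamma$ in $\R^2$ opposite to the band.

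We obtain a connected surface $\hat\Sigma\supset\Sigma$ and an extension of $\pr$ to it. There is a fixed $r>0$ such that, for each $p\in\hat\Sigma$, the component of $\pr^{-1}(D_r(\pr p))$ containing $p$ is mapped onto $D_r(\pr p)$ with connected fibers. Indeed, this is clear under $(A_{r_0/2})$ and deep inside the glued pieces, and near a band it follows from $v_z\ge0$. So the space of components of fibers is a connected covering of $\R^2$, and all fibers are connected. The area formula gives \eqref{eqn:P}. Applying \eqref{eqn:P} to the universal cover gives the last assertion.
\end{proof}

\section{Surfaces without nodal flux}\label{sec:zero}

\begin{thm}\label{thm:zero}
Let $\Sigma$ be complete and nonflat, with bounded curvature and $\mu=0$. Then $\Sigma$ is an elastica cylinder.
\end{thm}

\begin{proof}
Call such a surface a \emph{model}. We may assume $\nu\not\equiv0$. Then $\Sigma$ is noncompact, and by Proposition \ref{pro:proj} it is simply connected and satisfies \eqref{eqn:P}. In a global conformal coordinate $\zeta=s+it$ we write $g=e^{2u}|d\zeta|^2$.

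\smallskip
{\bf Step 1. $H$ changes sign.} Otherwise $\Delta+|A^\circ|^2=\Delta-2K+2H^2$ has a positive solution, namely $|H|$, or $\nu$ if $H\equiv0$. Fischer-Colbrie and Schoen \cite{FS} proved that for a complete metric on the disk, $\Delta-aK+P$ has no positive solution if $a\ge1$ and $P\ge0$. So $\Sigma\cong\C$. The positive solution is superharmonic, hence constant, and $A^\circ\equiv0$. This is impossible.

\smallskip
{\bf Step 2. The nodal set.} Where $\nabla H\ne0$ on $Z$, we have $\nu=0$. Hence $A(e_3)=-\nabla\nu=0$, and so $A=0$. Thus each component of $Z$ lies in a vertical plane $P$ tangent to $\Sigma$ along it, and $Y$ is constant on it.

Suppose that $\nabla H=0$ at a point of $Z$. By \eqref{eqn:W}, at least two nodal arcs cross there transversally. Write $\Sigma$ as a graph over $P$. The leading homogeneous term $r^mh(\theta)$ of the graph function is biharmonic, has $m\ge3$, and vanishes to third order on two different lines. If one of them is $\theta=0$, then $h'$ is a multiple of $\sin((m-1)\theta)\sin\theta$. This function has no double zero outside $\pi\mathbb Z$, a contradiction. So $\nabla H\neq0$ on $Z$.

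\smallskip
{\bf Step 3. Reflection.} Let $\gamma$ be a component of $Z$, let $\cR$ be the reflection in its plane, and let $r$ be the local Schwarz reflection across $\gamma$. The maps $Y\circ r$ and $-\cR Y$ solve \eqref{eqn:Y} with the same Cauchy data on $\gamma$. Therefore
\begin{equation}\label{eqn:refl}
Y\circ r=-\cR Y ,
\end{equation}
and $f\circ r$ equals $\cR f$ or $\cR\hat f$. Differentiating across $\gamma$ excludes the first case. So $f\circ r=\cR\hat f$ near $\gamma$. In particular $\hat f$ is finite near $Z$. It is finite off $Z$ as well, because $\hat f=\infty$ forces $\langle Y,\infty\rangle=0$.

Since $\Sigma$ is complete with bounded curvature, it is an analytic graph over a disk of fixed radius around each of its points. Hence, if $U\subset\Sigma$ is connected and open and $\hat f(U)$ has small diameter, every germ in $U$ of a solution $r$ of $f\circ r=\cR\hat f$ extends to $U$. By the monodromy theorem, $r$ extends to $\Sigma$. By analyticity it is an anticonformal involution satisfying \eqref{eqn:refl} everywhere. In particular $H\circ r=-H$, and $\gamma$ is a straight line of $\C$ or a hyperbolic geodesic of the disk.

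\smallskip
{\bf Step 4. The nodal domains.} They are the vertices of a tree whose edges are the nodal lines. Suppose that $\gamma_1,\gamma_2$ bound the same nodal domain $D$. Then $\tau=r_1r_2$ satisfies $f\circ\tau=\cR_1\cR_2f$, and the domains $\tau^mD$ are distinct. If $\cR_1\cR_2$ fixed a vertical line, then the images under $\tau^m$ of a small ball in $D$ would project into a bounded set, contrary to \eqref{eqn:P}. So the planes of $\gamma_1$ and $\gamma_2$ are parallel and distinct. If there were a third boundary line, then $(r_1r_2r_3)^2$ would act trivially on $\R^3$, and the same argument would give a contradiction. So $D$ has at most two boundary lines.

Suppose that $\Sigma$ is conformally the unit disk. Then $D$ is adjacent to an arc of the unit circle. Let $\rho=1-|\zeta|$ near a smaller arc. Bounded curvature and the Schwarz lemma give $e^u\gtrsim1/\rho$. As $|H|$ is positive and superharmonic, $|H|\gtrsim\rho$. The function $\log|H|+2u$ has Laplacian $-2H^2-|\nabla\log|H||^2\le0$, but it tends to $+\infty$ along the whole arc. This is impossible.

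Hence $\Sigma=\C$. We may normalize so that $Z=\{t=0\}$ or $Z=\{t\in\mathbb Z\}$. In the second case, by \eqref{eqn:refl}, the nodal lines lie in parallel equidistant planes, and the normal on the $j$-th line depends only on the parity of $j$.

\smallskip
{\bf Step 5. The normal is not constant on $Z$.} Suppose that $\n=\av$ on $Z$. In this step derivatives and integrals refer to $|d\zeta|^2$. We have $\Delta|H|=-|\Delta H|+2|\nabla H|\mathcal H^1|_Z$ and $|V_\av|\le|\nabla H|+|H|^{1/2}|\Delta H|^{1/2}$. So \eqref{eqn:flux} gives, for $\eta\ge0$,
\[
\int|\Delta H|\eta\le\int\big(|\nabla H|+|H|^{1/2}|\Delta H|^{1/2}\big)|\nabla\eta|+\int|H||\Delta\eta| .
\]
Put $m(\rho)=\int_{D_\rho}|\Delta H|$. Take $\eta$ cutting off between $D_\rho$ and $D_{\rho+h}$, and use
\[
\|\nabla H\|_{L^1(D_{\rho+h})}\le\epsilon h\,m(\rho+2h)+C_\epsilon h^{-1}\|H\|_{L^1(D_{\rho+2h})}.
\]
We get $m(\rho)\le\frac12m(\rho+2h)+Ch^{-2}\|H\|_{L^1(D_{\rho+2h})}$. The usual iteration in $h$ yields
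\[
m(\rho)\lesssim\rho^{-2}\int_{D_{2\rho}}|H| .
\]
As $H$ is bounded, $\Delta H\in L^1(\C)$. As $H$ is odd in $t$, $\int\Delta H=0$. So the functions $H(\rho\,\cdot)$ subconverge in $L^1_{loc}$, as $\rho\to\infty$, to a bounded odd harmonic function, that is, to $0$. Hence $m\equiv0$ and $H\equiv0$, a contradiction.

Thus $Z=\{t\in\mathbb Z\}$, and consecutive lines have opposite normals. We scale so that their planes are at distance $1$. Then $\tau(\zeta)=\zeta+2i$ acts as a horizontal translation of length $2$. These conclusions also hold for the models with $\nu\equiv0$.

\smallskip
{\bf Step 6. $\lambda\approx1$, with constants independent of the model.} If pointed models converge to a nonflat surface with bounded curvature, the limit is a model, and the distances between the planes converge. The normalized coordinates $\zeta_k$ converge too, up to the choice of origin and sign. Indeed, $\zeta_k\circ\zeta_\infty^{-1}$ are univalent on larger and larger disks, so they are asymptotically affine, and they respect the nodal lines.

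Call $q$ a \emph{core} if $\lambda\ge\lambda(q)/2$ on $B_{j\lambda(q)}(q)$. By compactness, we can fix $j$ so large that $\lambda(q)\approx1$ at every core of every model. By point selection, each $p$ is within distance $2j\lambda(p)$ of a core $q$ with $\lambda(q)\le\lambda(p)$. Hence $\lambda\gtrsim1$, and for each $M$ the pointed models with $\lambda(p)\le M$ form a compact family.

Suppose that $\lambda$ is unbounded along a sequence of models. We work on the cylinders $\Sigma/\tau$. Let $S$ be the set of $s$ whose circle contains a core. By compactness, $\lambda$ and $|u|$ are bounded where $\dist(s,S)$ is bounded. So there are components $(s_1,s_2)$ of $\R\setminus\overline S$, with $s_1$ finite say, whose length tends to $\infty$. The distance $\ell\le\infty$ between their boundary circles also tends to $\infty$. On the corresponding annulus let $\varrho$ be the distance to the circle $s=s_1$. Then $\lambda\approx1+\varrho$ on $\{\varrho<\ell/2\}$.

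A ball $B=B_{\lambda(p)/2}(p)$ cannot contain opposite normals, so it meets at most one nodal line. Thus the balls $\tau^mB$ are disjoint. Applying \eqref{eqn:P} to those with $|m|\le\lambda(p)$, we see that the mean of $\nu$ on $B$ is $\lesssim1/\lambda(p)$. It follows that $\nu\lesssim\lambda^{-1/3}$, that $\lambda|\nabla\nu|\lesssim\lambda^{-1/6}$, and, since $\nabla\nu=-A(e_3^\top)$, that
\begin{equation}\label{eqn:K}
|K|\lesssim\lambda^{-2-1/6}.
\end{equation}
The Jacobi equation along the normal geodesics from the circle $s=s_1$ gives
\[
\operatorname{Area}\{\varrho<r\}\lesssim r^2\Big(1+\int_{\{\varrho<r\}}|K|\Big),\qquad1\le r\le\ell/2 .
\]
Insert \eqref{eqn:K}, sum over dyadic annuli and use the discrete Gronwall inequality. The result is $\operatorname{Area}\{\varrho<r\}\lesssim r^2$.

Choose $r\to\infty$ with $r\le\ell/10$. The set $\{r\le\varrho\le2r\}$ separates the ends of the cylinder, and it is covered by a bounded number of balls $B_{\lambda/2}$. So a bounded chain of these balls joins two consecutive nodal lines. After scaling by $1/r$, the chain subconverges to a connected piece of a plane or of an elastica cylinder, because $\nu\to0$. The limit has two points with $H=0$, the same tangent plane and opposite normals. Neither surface has such points. This proves Step 6.

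\smallskip
{\bf Step 7. $\Sigma$ is a cylinder.} The pointed models now form a compact family. On $D=\{0<t<1\}$ we therefore have $|u|\lesssim1$ and $|H|\approx\dist(\cdot,\partial D)$. Let $e_1$ be normal to the planes of the nodal lines. For $\av\perp e_1$, the field $V_\av$ vanishes on $Z$, so its flux across $D$ is a constant, linear in $\av$. Choose a unit vector $\av\perp e_1$ for which this flux is zero.

The potential $L_\av$ of $V_\av$ can then be taken to vanish on $\partial D$. It is bounded, and $\dv(H^{-2}\nabla L_\av)=0$ because $V_\av=H^2\nabla(b_\av/H)$. If $L_\av\not\equiv0$, then in a limit of translates $|L_\av|$ would have a positive interior maximum, which is impossible. So $b_\av/H$ is constant. This means that
\begin{equation}\label{eqn:hyp}
\n\cdot\av=-Hh,\qquad\text{where }h=f\cdot\av-\mathrm{const}.
\end{equation}
On $Z$ we have $\nabla\n=0$, and hence $h=0$. So the nodal lines are straight, and parallel to a unit vector $T\perp\av,e_1$. Moreover $h$ is bounded.

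We claim that $h\ne0$ in $D$. Where $h=0$, \eqref{eqn:hyp} gives $|\nabla h|=1$ and $A\av=H\av$. So a zero set of $h$ in $D$ would be a complete plane curve, staying away from $\partial D$, with normal $\n$ and curvature $|H|\gtrsim1$. Along it $\n$ would cover the great circle $\av^\perp$. Since $\nu\ge0$, this forces $\av=\pm e_3$. But then $\nu=\mp Hh$ changes sign across the curve. The claim follows.

Put $p=\n\cdot\av$ and $w=\n\cdot T$. From $\Delta\n=-|A|^2\n-2\nabla H$ and \eqref{eqn:hyp}, the operator $\mathcal L=\Delta-2h^{-1}\nabla h\cdot\nabla+|A|^2-2H^2$ satisfies $\mathcal Lw=0$ and $\mathcal Lp=-2p/h^2$. Hence $\phi=w/p$ solves
\[
\dv(H^2\nabla\phi)=2H^2h^{-2}\phi .
\]
On $\partial D$, $p$ vanishes exactly to second order and $w$ at least to second order. So $\phi$ and $\nabla\phi$ are bounded. Testing with $\phi e^{-2\delta|s|}$, for small $\delta>0$, gives $\phi=0$. Thus $\n\cdot T\equiv0$, and $\Sigma$ is a cylinder.
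\end{proof}

\section{3-circle lemma along a nodal line}\label{sec:3c}

Let $y\in Z$ be regular. In its chart, let $y$ have $s=0$, and let $t_{-1}<t_0<t_1$ be the nodal line of $y$ and its two neighbors. Let $L_j(s)=L(s,t_j(s))$, and let $m_j\,ds$ be the measure $\mu$ on the $j$-th line. If $\sigma_j$ is the sign of $H$ between the lines $j$ and $j+1$, then $L_j'=\sigma_jm_j$. So the function
\begin{equation}\label{eqn:G}
G=\sigma_0(2L_0-L_1-L_{-1})\quad\text{satisfies}\quad G'=2m_0+m_1+m_{-1}\ge0 .
\end{equation}
Up to sign, $G$ is the difference of the values of $F$ on the two adjacent cross segments, and $|G|\lesssim1/\lambda$. Let $d^\pm$ be the values of $d$ on these segments.

We measure the failure of \eqref{eqn:refl} as follows. Let $W^\pm=|t_{\pm1}-t_0|$, let $\cR_s$ be the reflection in $Y(s,t_0(s))$, and put
\begin{gather*}
X(s,\theta)=Y(s,t_0+\theta W^+)+\cR_sY(s,t_0-\theta W^-),\\
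\fz(s)=\|X(s,\cdot)\|_{L^2(0,1)}+|X(s,1)|+|W^+-W^-| .
\end{gather*}
Here we use the Euclidean norm on $\R^{4,1}$, after translating and scaling so that $f=0$ and $\lambda=1$ at $(s,t_0(s))$. These norms are comparable at nearby points, and $\fz\lesssim1$. Define
\[
\fz_k(y)=\|\fz\|_{L^2(-k,k)},\qquad \fe(y)^2=\sum_{j=-1}^1\int_{-3}^3\nu(s,t_j(s))\,ds\approx\lambda(y)\big(G(3)-G(-3)\big).
\]

\begin{lem}\label{lem:3c}
For each $\epsilon>0$ there is $C_\epsilon$ such that, at every regular point of $Z$,
\begin{equation}\label{eqn:3c}
\fz_1\le\epsilon\,\fz_3+C_\epsilon\fe .
\end{equation}
Moreover,
\begin{equation}\label{eqn:Gz}
\lambda|G|+\lambda^{-1}|d^+-d^-|\lesssim\fz_1+\fe .
\end{equation}
\end{lem}

\begin{proof}
Normalize $f(y)=0$ and $\lambda(y)=1$. All derivatives of $Y$ and $t_j$ are bounded.

{\bf Step 1. The lines are almost straight.} Let $D$ denote $d/ds$ along the $j$-th line. By \eqref{eqn:Y} and \eqref{eqn:glaeser}, $|DY|\lesssim\sqrt\nu$. So on this line $Y$ is within $O(\fe)$ of its value $Y_j$ at $s=0$, and $\nu\lesssim\fe$.

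Put $\zeta'=1+it_j'$ and $W=\zeta'Y_\zeta$, so that $DY=2\operatorname{Re}W$. Since $Y$ is conformal and $Y_{\zeta\bar\zeta}$ is a real multiple of $Y$,
\[
\langle D^2Y,\im DW\rangle=\im\langle DW,DW\rangle=\im\big(\zeta'^4\langle Y_{\zeta\zeta},Y_{\zeta\zeta}\rangle\big)=-4t_j'(1-t_j'^2).
\]
So $t_j'=\langle D^2Y,\Xi\rangle$ with $\Xi$ bounded in $C^1$. Integrating by parts, we get
\[
\|t_j-\bar t_j\|_{L^2(-3,3)}\lesssim\fe,
\]
where $\bar t_j$ is the mean of $t_j$. Translate so that $\bar t_0=0$, and put $w^\pm=|\bar t_{\pm1}|$ and $\omega=w^+-w^-$.

{\bf Step 2. The equation for the asymmetry.} Let $\cR$ be the reflection in $Y_0$. Put $\check Y(s,t)=-\cR Y(s,-t)$ and $\bar X=Y-\check Y$, for $0\le t\le w^+$. In $L^2$, the functions $\bar X(s,\theta w^+)$ and $X(s,\theta)$ differ by $O(\fe+|\omega|)$. Both $Y$ and $\check Y$ solve \eqref{eqn:Y}, so
\begin{equation}\label{eqn:lin}
\Delta\bar X=B_1\cdot\nabla\bar X+B_0\bar X
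\end{equation}
with smooth bounded coefficients. On $t=0$ we have
\[
\bar X=2\big(Y-\langle Y,Y_0\rangle Y_0\big),\qquad \bar X_t=2\langle Y_t,Y_0-Y\rangle Y_0 ,
\]
and both are $O(\fe)$ in $L^2$. On $t=w^+$, with $c=Y_1+\cR Y_{-1}$,
\begin{equation}\label{eqn:top}
\bar X=c-\omega\,\cR Y_t(s,-w^-)+O_{L^2}(\fe+\omega^2).
\end{equation}
Note that $|c|+|\omega|\lesssim\fz_1+\fe$.

{\bf Step 3. Proof of \eqref{eqn:3c}.} If it fails for some $\epsilon$, there is a sequence with $\fe/\fz_3\to0$ and $\fz_1>\epsilon\fz_3$. In particular $\fe\to0$. In a subsequential limit the lines are straight and $A=0$ on them. Also $\bar X\equiv0$ in the limit, by unique continuation, and so $\omega\to0$.

Now divide $\bar X$, $c$ and $\omega$ by $\fz_3$. These quotients are bounded, the first in $L^2$, and we pass to limits $X_\infty,c_\infty,\omega_\infty$. The boundary values on $t=0$ and $t=w^+$ converge in $L^2$. Solutions of \eqref{eqn:lin} are bounded in $H^{1/2}$, locally up to these boundaries, by their $L^2$ norms in the interior and on the boundary. So the convergence is strong in $L^2$ for $|s|<2$. The limit solves a linear elliptic system with analytic coefficients and has zero Cauchy data on $t=0$. Hence $X_\infty=0$.

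On the limiting line $t=-w^-$ we have $Y_t=H_t\tilde f$, with $H_t\ne0$. The direction of $\tilde f$ is not constant. So \eqref{eqn:top} forces $c_\infty=0$ and $\omega_\infty=0$. Thus $\fz_1/\fz_3\to0$, a contradiction.

{\bf Step 4. Proof of \eqref{eqn:Gz}.} Let $b=b_{e_3}$. The components of $\check Y$ corresponding to $H$ and $b$ are $-H(s,-t)$ and $-b(s,-t)+O(\fe)$, the error being in $C^1$. Now $F$ is the integral of $Hb_s-bH_s$ over a cross segment. So, up to $O_{L^2}(\fe+|\omega|)$, $G(s)$ is the integral over $0<t<w^+$ of an expression which is linear in $\bar X$ and $\bar X_s$, with smooth bounded coefficients. Multiply by a bump function and integrate by parts in $s$. This bounds an average of $G$ by $C(\fz_1+\fe)$. The oscillation of $G$ is $O(\fe^2)$, and the bound for $G$ follows.

Next, Green's formula for \eqref{eqn:lin} gives $|\int\varphi\,\bar X_t(s,w^+)\,ds|\le C(\varphi)(\fz_1+\fe)$ for smooth $\varphi$ supported in $(-1,1)$. On the nodal lines, $Y_t=H_t\tilde f+O(\sqrt\nu)$. Writing $f_j,\n_j$ for the values on the $j$-th line, we conclude that $f_1-\cR f_{-1}$ is a smooth matrix times $\bar X_t(s,w^+)$, up to $O_{L^2}(\fe+|\omega|)$. Also $\n_1+\cR\n_{-1}$, $\n_0+\cR\n_0$ and $f_0-\cR f_0$ are $O(\fe+|c|)$. The expression defining $d$ is unchanged by $(f,\n)\mapsto(\cR f,-\cR\n)$, and it is averaged against a bump function. This gives the bound for $d^+-d^-$.
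\end{proof}

By \eqref{eqn:G}, \eqref{eqn:3c} and \eqref{eqn:Gz}, $G'\gtrsim G^2$ holds on average with respect to arc length. The next proposition is the form of this Riccati inequality that we shall use.

\begin{pro}\label{pro:ric}
Let $J$ be an arc of $Z$ of length $2r$, centered at $y$ and consisting of regular points. Then $|G(y)|\lesssim1/r$. If $\lambda(y)\le r$, then on the middle half $J'$ of $J$,
\begin{equation}\label{eqn:ric}
\mu(J')+\int_{J'}\lambda^{-1}(\fz_1+\fe)^2\,ds\lesssim1/r .
\end{equation}
\end{pro}

\begin{proof}
If $\lambda(y)>r$, the first claim follows from $|G|\lesssim1/\lambda$. So assume $\lambda(y)\le r$; then $\lambda\le2r$ on $J$. Let $\ell$ be the arc length from $y$, so that $d\ell\approx\lambda\,ds$, and put $\psi=r-|\ell|+\lambda$. The weight $\psi^2/\lambda$ changes by a bounded factor on $s$-intervals of bounded length, and it is $\lesssim r$ near the ends of $J$.

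Square \eqref{eqn:3c} and integrate against this weight. For a small fixed $\epsilon$, the term with $\fz_3$ is absorbed, up to an error $O(r)$ from the ends. With \eqref{eqn:Gz} we obtain
\[
\int_J\psi^2G^2\,d\ell\lesssim\int_J\frac{\psi^2}{\lambda}(\fz_1+\fe)^2ds\lesssim r+\int_J\psi^2\,dG\lesssim r+\int_J\psi|G|\,d\ell .
\]
By the Cauchy--Schwarz inequality, all these terms are $\lesssim r$. This gives \eqref{eqn:ric}. Since $G$ is monotone, $|G|\ge|G(y)|$ on one half of $J$. Hence $r^3G(y)^2\lesssim r$.
\end{proof}

We record one consequence of \eqref{eqn:glaeser}. On a regular arc $J\subset Z$ of length $T$,
\begin{equation}\label{eqn:osc}
\operatorname{osc}_J\n\lesssim\big(T\mu(J)\big)^{1/2}.
\end{equation}

\section{Regular points of small scale}\label{sec:small}

Let $\cC$ be the class of complete surfaces on which $\lambda$ takes the value $1$ and every point with $\lambda<1/2$ is regular. The curvature of such a surface is not assumed to be bounded.

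\begin{pro}\label{pro:comp}
Let $(\Sigma_k,q_k)$ be pointed surfaces with $\lambda(q_k)=1$. Suppose that $B_k(q_k)$ is relatively compact and that all its points with $\lambda<1/2$ are regular. Then a subsequence converges smoothly to a surface in $\cC$.
\end{pro}

\begin{proof}
Fix a large universal $C_1$. Let $\delta(x)\ge\lambda(x)/2$ be the largest radius such that $C_1^{-1}\le\lambda/\lambda(x)\le C_1$ on $B_{\delta(x)}(x)$.

{\bf Claim.} There is a universal $j$ such that no point $x$ with $\delta(x)<\infty$ has the following property: $B_{j\delta(x)}(x)$ is relatively compact and consists of regular points, and $\delta\ge\delta(x)/2$ on it.

Assume the claim. If $\lambda(x)\le1/4$, then $B_{1/4}(x)$ is regular, and point selection gives $\delta(x)\gtrsim1$. So $\lambda$ is bounded below on $B_R(q_k)$ in terms of $R$, and the proposition follows.

Suppose that the claim fails along a sequence with $j\to\infty$. Scale so that $\delta(x)=1$, and put $\varepsilon=\lambda(x)\le2$. On each fixed ball about $x$ we have $\lambda\approx\varepsilon$, with constants depending on the radius. By Proposition \ref{pro:ric}, the left side of \eqref{eqn:ric} is at most some $\beta\to0$ on all nodal arcs of bounded length in such a ball. We shall prove that $d/\varepsilon$ is asymptotically constant on $B_2(x)$. As $d\approx\lambda$ with universal constants, this contradicts $\delta(x)=1$ when $C_1$ is large.

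Starting from any nodal point in a fixed ball, number the nodal lines $0,1,2,\dots$ along the transversal and parametrize them all by $s$. Let $f_i,\n_i$ be the values on the $i$-th line, and let $d_i$ belong to the cross segment between the lines $i$ and $i+1$. For odd $m$, put $\alpha_m=|\n_0+\n_m|$. If $\alpha_m\neq0$ at the starting point, let $\av$ be the direction of $\n_0+\n_m$ there. Let $\Phi(s)$ be the flux of $V_\av$ through the transversal between the lines $0$ and $m$. Since $m$ is odd, the two lines contribute with the same sign, and we may choose the sign of $\Phi$ so that
\begin{equation}\label{eqn:Phi}
d\Phi=(\n_0\cdot\av)|\nabla H|\,d\ell_0+(\n_m\cdot\av)|\nabla H|\,d\ell_m .
\end{equation}
Here $\ell_i$ is arc length on the $i$-th line. At the starting point, $\n_0\cdot\av=\n_m\cdot\av=\alpha_m/2$.

{\bf Step 1. $d$ is asymptotically constant along transversals of bounded length.} In this step constants may depend on the ball. Put $h=m\varepsilon$, and call an $s$-interval of length $m$ a window. By \eqref{eqn:Gz}, \eqref{eqn:ric} and the Cauchy--Schwarz inequality, for $h$ small or $m=1$,
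\begin{equation}\label{eqn:mean}
\text{the mean of }\max_{i\le3m}|d_i-d_0|\text{ over a window is }\lesssim\varepsilon(\beta h)^{1/2}.
\end{equation}
So it is enough to show that the functions $d_i/\varepsilon$ are asymptotically equicontinuous in arc length. This is clear if $\varepsilon$ stays bounded below. Assume that $\varepsilon\to0$ and that $h$ is small.

If $\alpha_m\ge CT^{1/2}$, then by \eqref{eqn:osc} both coefficients in \eqref{eqn:Phi} remain at least $\alpha_m/4$ over a length $T$. Since $|\Phi|\lesssim m/\varepsilon$, this forces $\alpha_mT\lesssim h$. Taking $T=h^{2/3}$, we obtain $\alpha_m\lesssim h^{1/3}$. Hence, on a window, all the vectors $(-1)^i\n_i$ with $i\le m$ are within $O(h^{1/3})$ of one unit vector $\n_*$. Therefore
\begin{equation}\label{eqn:gap}
\sum_{i<m}d_i=|\n_*\cdot(f_m-f_0)|+O(h^{4/3}),
\end{equation}
and the right side is constant on the window up to $O(h^{4/3})$.

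So $\bar d_m=m^{-1}\sum_{i<m}d_i$ has oscillation $\lesssim\varepsilon h^{1/3}$ on a window. By \eqref{eqn:mean}, $|\bar d_m-\bar d_{3m}|\lesssim\varepsilon h^{1/3}$. Summing over the powers of $3$ gives $|d_0-\bar d_m|\lesssim\varepsilon h^{1/3}$ when $m$ is such a power. Thus $d_0/\varepsilon$ has oscillation $\lesssim h^{1/3}$ on arcs of length $h\geq\varepsilon$, as required.

{\bf Step 2. $\alpha_m\to0$, uniformly for odd $m\le\max(1,c/\varepsilon)$.} Here $c$ is a small constant. Suppose that $\alpha_m\to\alpha>0$ along a subsequence. Reversing $s$ if necessary, we may assume $\Phi\ge0$ at the starting point. We move the transversal in the direction of increasing $s$.

As long as it stays in a fixed ball, both coefficients in \eqref{eqn:Phi} remain at least $\alpha/4$, by \eqref{eqn:osc}. By Step 1, the values of $\lambda$ on the transversal are comparable with universal constants. Hence, with universal constants,
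\[
\Phi\lesssim m/\lambda,\qquad \frac{d\Phi}{d\ell_0}\gtrsim\frac{\alpha}{\lambda^2}\gtrsim\frac{\alpha\Phi^2}{m^2}.
\]
After length $1/2$ we have $\Phi\ge c'\alpha/\varepsilon^2$, with $c'$ independent of the term of the sequence. From then on the length of the transversal, which is $\approx m\lambda\lesssim m^2/\Phi$, remains bounded. The differential inequality makes $\Phi$ infinite within a bounded length. All this takes place in a fixed ball, which is a contradiction.

{\bf Step 3.} Take the largest $m$ allowed in Step 2. Then \eqref{eqn:gap} and the sentence following it hold with errors $o(1)$, on windows of definite arc length. By Step 1, the left side of \eqref{eqn:gap} is $md_0(1+o(1))$. So $d/\varepsilon$ is asymptotically constant along nodal lines as well as transversals. This proves the claim.
\end{proof}

\begin{lem}\label{lem:shallow}
There is $c_0>0$ such that, on a surface in $\cC$, every point with $\lambda<c_0$ is shallow. In particular \eqref{eqn:P} holds.
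\end{lem}

\begin{proof}
By \eqref{eqn:F}, it suffices to show that $|F|\le C_2$ on cross segments near regular points, for a universal $C_2$. Suppose that $|F|>C_2$ on one of them, with $C_2$ large. Then $\lambda\lesssim1/C_2$ there. Follow a nodal line through an endpoint as long as $\lambda\le1/4$. By Proposition \ref{pro:ric}, $|G|\lesssim1$ along the way. By \eqref{eqn:G}, $F$ therefore changes by $O(1)$, and so $\lambda\lesssim1/C_2$ persists.

Thus the whole line is regular, and Proposition \ref{pro:ric} gives $G\equiv0$ on it. So $|F|$ is constant along the line, with the same value on both sides. The argument now applies to the two neighboring lines, and so on. The strips between these lines form an open and closed set on which $\lambda\lesssim1/C_2$. This contradicts the existence of a point with $\lambda=1$.
\end{proof}

\begin{lem}\label{lem:zeroC}
A surface in $\cC$ with $\mu=0$ is an elastica cylinder.
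\end{lem}

\begin{proof}
By Theorem \ref{thm:zero}, we need only bound $\lambda$ from below. Let $\Omega$ be a component of $\{\lambda<c_0\}$ containing a point with $\lambda\ll c_0$. On $\Omega$, the nodal lines are straight in the coordinate $\zeta$ and lie in vertical planes, and \eqref{eqn:refl} holds in each chart. So the planes of the two neighbors of a line are mirror images in the plane of that line.

If two consecutive planes are parallel, then all of them are parallel and equidistant, and $\lambda\approx c_0$ throughout $\Omega$. This is excluded. So consecutive planes meet in a vertical line. Starting from a point with $\lambda\ll c_0$, follow a nodal line in the direction in which its distance to the next plane decreases. This distance is comparable to $\lambda$, so we remain in $\Omega$. The points are shallow, so we move horizontally at a definite speed. Thus $\lambda\to0$ within finite length, which contradicts completeness.
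\end{proof}

\section{Answers to Q1 and Q2}\label{sec:proof}

The remaining task is to prove:

\begin{pro}\label{pro:C}
Every surface in $\cC$ is an elastica cylinder.
\end{pro}

Let $\Sigma\in\cC$. Let $I$ be its set of irregular points, so that $\lambda\ge1/2$ on $I$. Put $U_R=\{\dist_*(\cdot,I)\le R\}$. We prove a lower bound for $\mu$ near $I$ and an upper bound which ignores most of the regular set, and then compare them.

\subsection{Two estimates for the nodal flux}

\begin{lem}\label{lem:lower}
There is a universal $R_1$ such that $\mu\big(B_{R_1\lambda(p)}(p)\cap U_{R_1}\big)\ge1/(R_1\lambda(p))$ for every $p\in I$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $R_1=k\to\infty$. Apply point selection to $\lambda$ on the irregular set, with $j=k/4$, and scale so that the selected point $q_k$ has $\lambda=1$. By Proposition \ref{pro:comp}, a subsequence converges to a surface in $\cC$. Every fixed ball about $q_k$ eventually lies in $U_k$, so the limit has $\mu=0$. By Lemma \ref{lem:zeroC} it is an elastica cylinder. Then $q_k$ is regular for large $k$, a contradiction.
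\end{proof}

Let $C_3$ exceed the $\dist_*$-length of every cross segment. We may assume that $R_1\ge2C_3+3$.

\begin{lem}\label{lem:upper}
If $\xi\ge0$ is Lipschitz with compact support, then
\[
\int\xi\,d\mu\lesssim\int_{U_{R_1-1}}\lambda^{-2}|\nabla\xi|\,dA+\int_{Z\setminus I}|G|\,|d\xi| .
\]
\end{lem}

\begin{proof}
Let $\chi$ be equal to $1$ on $U_{C_3}$ and to $0$ outside $U_{C_3+1}$, with $0\le\chi\le1$ and $|\nabla\chi|\lesssim1/\lambda$. Between the lines $j$ and $j+1$ in a regular chart, put
\[
\Theta=\sigma\big(L-\tfrac12(L_j+L_{j+1})\big).
\]
This does not depend on the chart, and $|\Theta|\lesssim1/\lambda$. We have $\sigma\,dL=d\Theta+\frac12(m_j-m_{j+1})\,ds$, and $\Theta$ jumps by $G/2$ across $Z$. In \eqref{eqn:flux}, split $\sigma\,dL$ by means of $\chi$ and $1-\chi$, and integrate the term with $d\Theta$ by parts. We obtain
\begin{multline*}
2\int\xi\,d\mu=\int d\xi\wedge(\chi\sigma\,dL+\Theta\,d\chi)-\frac12\int_Z(1-\chi)G\,d\xi\\
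-\frac12\int(m_j-m_{j+1})\Big(\int_{t_j}^{t_{j+1}}(1-\chi)\xi_t\,dt\Big)ds ,
\end{multline*}
where the last integral runs over the family of all cross segments outside $I$.

The first two terms have the required bound, since $|dL|\lesssim\lambda^{-2}$. So does the contribution of the cross segments on which $\chi\not\equiv0$, because they lie in $U_{R_1-1}$ and $m_j\lesssim1/\lambda$. Any other cross segment, with values $\xi_j,\xi_{j+1}$ at its ends, contributes
\[
-\tfrac12(m_j-m_{j+1})(\xi_{j+1}-\xi_j)\le\tfrac12(m_j\xi_j+m_{j+1}\xi_{j+1}).
\]
Each nodal point belongs to at most two cross segments. So these contributions add up to at most $\int\xi\,d\mu$, which is absorbed on the left.
\end{proof}

\subsection{Counting irregular points}

For $r\in2^{\mathbb Z}$, let $\mathcal P_r$ be a maximal $r/10$-separated subset of $\{p\in I:r\le\lambda(p)<2r\}$. Call a point $p$ \emph{$\vartheta$-vertical} if $\nu\le\vartheta$ on $B_{\lambda(p)/2}(p)$. Let $M(r,\rho)$ be the number of points of $\mathcal P_r$ which project into the disk $D_\rho$, and let $N(r,\rho)$ be the number of those which are not $\vartheta$-vertical.

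Each of the latter has $\int\nu\ge c(\vartheta)r^2$ on $B_{3\lambda(p)/4}(p)$, and these balls have bounded overlap. So \eqref{eqn:P} gives, for disks with any center,
\begin{equation}\label{eqn:N}
N(r,\rho)\le C(\vartheta)(1+\rho/r)^2 .
\end{equation}
The projection does not see the vertical points. The next lemma controls them.

\begin{lem}\label{lem:count}
There are universal $\vartheta$ and $C$ such that
\[
M(r,\rho)\le\sum_{r'\le r}(r/r')^{1/2}N(r',\rho+Cr).
\]
\end{lem}

\begin{proof}
We claim that there is $C_4$ such that, for each $\Lambda\in2^{\mathbb N}$ with $\Lambda\ge C_4$, the following holds if $\vartheta$ is small. For each $\vartheta$-vertical $p\in\mathcal P_r$ there is $q\in\mathcal P_{r/\Lambda}$ which is joined to every point of $B_{r/20}(p)$ by a geodesic of length at most $C_4r$, along which $|K|\le r^{-2}$.

To see this, take $r=1$ and a sequence of irregular $\vartheta$-vertical points $p_k$ with $\vartheta\to0$. After passing to a subsequence, there is $R\in[1,\infty]$ such that the curvature is uniformly bounded on $B_{R'}(p_k)$ for $R'<R$, and $\sup_{B_{R'}(p_k)}|A|\to\infty$ for $R'>R$. The balls $B_R(p_k)$ subconverge to a flat ball in a vertical plane or elastica cylinder. Its curvature is universally bounded, because $\lambda(p_k)\ge1$. If $R$ exceeded a universal constant, then $\lambda(p_k)<2$ would make the limit a cylinder of width $\approx1$, and $p_k$ would be regular. So $R\lesssim1$.

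There are points $x_k$ with $\dist(p_k,x_k)\to R$ and $\lambda(x_k)\to0$. On a minimizing geodesic from $p_k$ to $x_k$, take the point at distance $3/(2\Lambda)$ from $x_k$. There $\lambda\to3/(2\Lambda)$, if $\Lambda$ is large. This point is irregular, because $\lambda(x_k)\to0$. Let $q$ be a point of $\mathcal P_{1/\Lambda}$ within distance $1/(10\Lambda)$ of it. In the limit $q$ lies in the interior of the flat ball, which is convex. The claim follows.

By Rauch's comparison theorem, the endpoints of such geodesics from a given $q$ fill an area $\lesssim r^2$. So a given $q$ serves at most $C_5$ points $p$, with $C_5$ independent of $\Lambda$. Hence
\[
M(r,\rho)\le N(r,\rho)+C_5M(r/\Lambda,\rho+C_4r).
\]
Choose $\Lambda\ge C_5^2$ and iterate. The process ends because $\lambda\ge1/2$ on $I$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:C}}
Fix $\vartheta$ as in Lemma \ref{lem:count}, and put
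\[
S(\rho)=\sup_rN(r,\rho)/r,\qquad\rho\ge1 .
\]
This function is nondecreasing, and $S(\rho)\lesssim\rho^2$ by \eqref{eqn:N}. We claim that, with a universal $C$, for every $\epsilon>0$,
\begin{equation}\label{eqn:S}
S(\rho)\le\epsilon S(C\rho)+C_\epsilon/\rho .
\end{equation}

For $r\ge\rho/(2R_1)$ we have $N(r,\rho)/r\lesssim1/\rho$ by \eqref{eqn:N}. Let $r<\rho/(2R_1)$, and let $\mathcal S$ be the finite set counted by $N(r,\rho)$. Put
\[
\eta=\min\big(1,(2-\dist(\cdot,\mathcal S)/\rho)_+\big).
\]
The balls $B_{R_1\lambda(p)}(p)$, $p\in\mathcal S$, lie in $\{\eta=1\}$, and they have bounded overlap by \eqref{eqn:N}. So Lemma \ref{lem:lower} gives
\begin{equation}\label{eqn:low}
N(r,\rho)/r\lesssim\int_{U_{R_1}}\eta\,d\mu .
\end{equation}

We now modify $\eta$ so that it vanishes on the nodal lines which stay away from $I$. Let $\ell(x,q)$ be the distance along $Z$. For $x\in Z$ define
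\[
\tilde\eta(x)=\sup_{q\in Z\cap U_{R_1}}\big(\eta(q)-\ell(x,q)/\rho\big)_+ ,
\]
with the value $0$ if there is no such $q$ on the component of $x$. Then $0\le\tilde\eta\le\eta$, $\tilde\eta=\eta$ on $Z\cap U_{R_1}$, and $\tilde\eta$ is $1/\rho$-Lipschitz along $Z$. By a partition of unity, there is a compactly supported Lipschitz function $\xi\ge0$ with $\xi=\tilde\eta$ on $Z$ and $\xi=\eta$ on $U_{R_1-1}$. We apply Lemma \ref{lem:upper} to $\xi$.

Each point of $U_{R_1}$ within distance $3\rho$ of $\mathcal S$ has $\lambda\lesssim\rho$. It lies at bounded $\dist_*$-distance from a point of some $\mathcal P_{r'}$, with $r'\lesssim\rho$, which projects into $D_{C\rho}$. Each such point of $\mathcal P_{r'}$ contributes $O(1/\rho)$ to the first integral in Lemma \ref{lem:upper}.

For the second integral, let $x\in Z\setminus I$ with $\tilde\eta(x)>0$. Let $q$ be the point of $Z\cap U_{R_1}$ nearest to $x$ along $Z$, and let $\ell=\ell(x,q)\le\rho$. Proposition \ref{pro:ric} and the bound $|G|\lesssim1/\lambda$ give
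\[
|G(x)|\lesssim1/(\lambda(q)+\ell).
\]
The regular points of $Z$ at bounded $\dist_*$-distance from a point of $\mathcal P_{r'}$ are covered by a bounded number of nodal arcs of length $\approx r'$. So this point of $\mathcal P_{r'}$ contributes $O(\rho^{-1}\log(2+\rho/r'))$ to the second integral.

Combining these bounds with \eqref{eqn:low} and Lemma \ref{lem:count}, and enlarging $C$, we find
\[
\frac{N(r,\rho)}r\lesssim\frac1\rho\sum_{r'\le C\rho}M(r',C\rho)\log\Big(2+\frac\rho{r'}\Big)\lesssim\frac1\rho\sum_{r'\le C\rho}\Big(\frac\rho{r'}\Big)^{1/2}N(r',C'\rho).
\]
The terms with $r'\le\epsilon^2\rho$ add up to $O(\epsilon S(C'\rho))$. By \eqref{eqn:N}, the others add up to at most $C_\epsilon/\rho$. This proves \eqref{eqn:S}.

Take $\epsilon<C^{-3}$ in \eqref{eqn:S} and iterate. Since $S(\rho)\lesssim\rho^2$, we obtain $S(\rho)\lesssim1/\rho$. As $S$ is nondecreasing, $S\equiv0$. By Lemma \ref{lem:count}, $I$ is empty.

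All nodal lines are now complete and regular. Proposition \ref{pro:ric} gives $G\equiv0$, so $\mu=0$ by \eqref{eqn:G}. Lemma \ref{lem:zeroC} finishes the proof. \qed

\subsection{Proofs of the main results}

After a rotation, the hemisphere is $\{\nu\ge0\}$. We first observe that there is a universal $C_6$ such that
\begin{equation}\label{eqn:reg}
p\text{ is regular whenever }B_{C_6\lambda(p)}(p)\text{ is relatively compact.}
\end{equation}
Otherwise, point selection on the irregular set would produce irregular points $q_k$ which, after scaling and passing to a subsequence, satisfy the hypotheses of Proposition \ref{pro:comp}. By Proposition \ref{pro:C} the limit is an elastica cylinder. So $q_k$ is regular for large $k$, a contradiction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Sigma$ is not a plane, then $\lambda$ is finite, and all points are regular by \eqref{eqn:reg}. After a dilation $\Sigma\in\cC$, and Proposition \ref{pro:C} applies.
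\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Consider a sequence with $R_i|A(p_i)|\to\infty$. Since $\lambda(p_i)\le1/|A(p_i)|$, we have $R_i/\lambda(p_i)\to\infty$. Scale so that $\lambda(p_i)=1$. By \eqref{eqn:reg}, every fixed ball about $p_i$ eventually consists of regular points. By Propositions \ref{pro:comp} and \ref{pro:C}, a subsequence converges smoothly to an elastica cylinder. The theorem follows by contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On an elastica cylinder, $H$ vanishes transversally along the inflection lines, and consecutive lines have opposite normals. So a surface which is sufficiently close to it in $C^3$ has two points in $\{H=0\}$ at which the sum of the values of $\nu$ is less than $\delta$. Part (1) now follows from Theorem \ref{thm:local}. The Gauss image of an elastica cylinder contains antipodal points, so (2) follows from Theorem \ref{thm:main}.
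\end{proof}

\end{document}
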